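\documentclass[11pt]{article}

\usepackage{amsmath, amsfonts, amssymb, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{remarks}[remark]{Remarks}
\def\reals{\mathbb{R}}
\def\Ex{\mathbb{E}}
\def\eps{\varepsilon}
\def\Ot{\widetilde O}
\def\states{\varOmega}
\def\calA{\mathcal{A}}
\def\calG{\mathcal{G}}
\def\muhat{\hat\mu}
\def\yhat{\hat y}
\def\tp{\mathsf{T}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{\bf On approximating the volume of a polytope\\ in subcubic time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Markov chain algorithms for volume are usually costed in steps or
oracle calls. We count bit operations instead, and show that the volume
of a polytope with $m$ facets can be approximated within a factor
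$1\pm\eps$ in expected time $\Ot(m^{2.78}\eps^{-2})$. No preliminary
rounding or warm start is assumed. With schoolbook matrix
multiplication the exponent is~3, as for Gaussian elimination. Earlier
bounds are at least quartic when $m$ is proportional to the dimension.
The algorithm simulates a Markov chain with momentum, to logarithmic
precision, at a cost per collision that is sublinear in the size of
the state.
\end{abstract}

\section{Discussion}
A Markov chain Monte Carlo algorithm has two costs: the number of steps
the chain must make, and the work needed to make a step faithfully on
a computer. Most of the theory concerns the first. Jerrum~\cite{Jer03}
took up the second, asking how closely an implemented chain must follow
an ideal one in order to inherit its guarantees. He found three regimes,
according as small errors contract, persist or grow. The ball walk of
Lov\'asz and Simonovits~\cite{LS93} falls in the first, so logarithmically
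many bits suffice for it. We pursue the question that lies behind this
analysis. When everything is counted, how long does it take to sample
from a convex body and to estimate its volume?

For this question the body should be given explicitly, so take a
polytope in~$\reals^n$ with $m$ facets. Think of $m$ as proportional
to~$n$. Already for a parallelepiped the volume is a determinant, which
takes $n^3$ operations by Gaussian elimination, or $n^\omega$ with fast
matrix multiplication. For general polytopes the known bounds are much
higher. Since the algorithm of Dyer, Frieze and Kannan~\cite{DFK91}, the
number of membership queries has come down to $\Ot(n^3)$, first for
well-rounded bodies (Cousins and Vempala~\cite{CV18}) and recently for
all bodies (Liu, Peng, Stepin and Tang~\cite{LPST26}). But it takes
time $n^4$ just to write down $n^3$ query points. The best running times
we know of are $\Ot(mn^{3.7})$, due to Jia, Laddha, Lee and
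Vempala~\cite{JLLV}, and $\Ot(m^2n^{\omega-1/3})$, due to Lee and
Vempala~\cite{LV18}. The latter is about $n^{4.04}$ when $m=O(n)$.
We obtain $\Ot(m^{2.78})$.

Three things have to be arranged at once.
\begin{enumerate}
\item The geometry must be cheap to maintain. We never estimate a
covariance matrix. The target distributions carry a logarithmic barrier
that is gradually removed, and along this path it is enough to know the
mean distance to each facet within a constant factor.

\item The chain must need few events. Ours moves with momentum and is
kicked away from the facets at random times. It makes $\Ot(m^{3/2})$
kicks along the whole path, and $\Ot(\sqrt m\,)$ copies of it suffice for
the volume.

\item Each event must be cheap. A kick changes every coordinate of the
state, so performing all the kicks explicitly would cost $m^3$. We only
record them, evaluate single coordinates on demand, and occasionally
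update all copies together by a matrix product. Rounding errors add up
without being amplified, as in Jerrum's middle regime.
\end{enumerate}

Many of the ingredients have a history. The cone on which we work is a
version of the ``pencil'' of Lov\'asz and Vempala~\cite{LV06}, whose
product estimator we also use. Cooling a barrier on an accelerating
schedule is from~\cite{LV18}, following~\cite{CV18}. Our chain is a
relative of the billiard walk~\cite{GP14} and of the zig-zag
process~\cite{BFR19}. The test function in its analysis comes from the
theory of hypocoercivity~\cite{DMS15}. That momentum gains a square root
in relaxation time under convexity was shown by Cao, Lu and
Wang~\cite{CLW23}; see Lu and Wang~\cite{LW22} for piecewise deterministic
processes, and Eberle and L\"orler~\cite{EL24} for billiards. The last of
these results is used to save membership queries in~\cite{LPST26}.
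Mangoubi and Vishnoi~\cite{MV19} save time by seldom checking distant
facets, and fast matrix multiplication is applied to the ball walk
in~\cite{JLLV}. Our balance between direct summation and matrix products
resembles Matou\v sek's~\cite{Mat91}. Finally, low-rank maintenance of a
projection is standard in linear programming~\cite{Vai89,CLS19}, and we
adapt the dyadic rule described in~\cite{LV21}.

The contribution here is a chain for which all three requirements can be
met together, and the running time that results. The requirements are
treated in \S\ref{sec:cool}, \S\ref{sec:ideal} and \S\ref{sec:impl}
respectively, and the algorithm is assembled in~\S\ref{sec:app}.

\section{Definitions and preliminaries}
The input is an accuracy $0<\eps<1/2$, a number~$R$, and a polytope
$$
K=\{x\in\reals^n: a_i\cdot x\leq1\text{ for }1\leq i\leq m\},
\qquad B(0,1)\subseteq K\subseteq B(0,R).
$$
Thus $|a_i|\leq1$ and $n<m$. Let $L$ be an integer that bounds the bit
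length of each (rational) coefficient, exceeds a suitable absolute
constant, and satisfies
$$H:=2^L\geq mR/\eps.$$
The notation $\Ot$ hides a fixed power of~$L$. Since $L$ is large, we may
assume that each $\Ot(1)$ factor we meet is at most $H^{1/10}$.

Time means bit operations on a random access machine. Fix exponents
$\omega\leq3$ and $\omega'\leq5/2$ such that bilinear algorithms multiply
an $m\times m$ matrix by an $m\times m$ matrix in $O(m^\omega)$
operations, and by an $m\times\lceil\sqrt m\,\rceil$ matrix in
$O(m^{\omega'})$ operations. One may take $\omega<2.38$~\cite{CW90} and
$\omega'<2.05$~\cite{LG12}. For entries of $\Ot(1)$ bits these products
can be found exactly in time $\Ot(m^\omega)$ and $\Ot(m^{\omega'})$.

A finite output cannot approach a continuous distribution in total
variation. We say that $\widehat X$ is {\it $\eps$-close\/} to~$X$ if the
two can be coupled so that $\Pr[\,|\widehat X-X|>\eps]\leq\eps$. This is
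the coupling form of the Prohorov metric used in~\cite{Jer03}.

We need four known facts about log-concave distributions. Recall that
affine images of such distributions are again log-concave.

\begin{theorem}\label{thm:facts}
Let $X$ have a log-concave density $e^{-W}$ on an open convex subset
of~$\reals^d$, and let $\phi$ be smooth.
\begin{enumerate}
\item[(a)] {\rm(Nguyen, Wang; see~\cite{FMW16}.)} $\Var W(X)\leq d$.
\item[(b)] {\rm(Brascamp and Lieb~\cite{BL76}.)} If $W$ is smooth with
positive definite Hessian, then
$\Var\phi\leq\Ex[\nabla\phi\cdot(\nabla^2W)^{-1}\nabla\phi]$.
\item[(c)] {\rm(Klartag~\cite{Kla23}.)}
$\Var\phi\leq O(\log 2d)\,\|\Cov X\|\,\Ex|\nabla\phi|^2$, where the norm
is the operator norm.
\item[(d)] {\rm(See~\cite{BP65}.)} If $d=1$, $X\geq0$ and $\Ex X=1$, then
$\Ex X^2\leq2$, $\Pr[X\leq t]\leq t$ and $\Pr[X\geq t]\leq e^{1-t}$ for
all $t>0$.
\end{enumerate}
\end{theorem}

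\section{Main result}
\begin{theorem}\label{thm:main}
There are randomised algorithms that, given $K$, $R$ and~$\eps$,
\begin{enumerate}
\item estimate $\vol K$ within a factor $1\pm\eps$, with probability at
least $3/4$, in expected time
$$\Ot\big(m^{7/4+\omega'/2}\eps^{-2}+m^\omega\big);$$
\item produce $\lceil\sqrt m\,\rceil$ points that are jointly $\eps$-close
to independent uniform points of~$K$, in expected time
$\Ot(m^{7/4+\omega'/2}+m^\omega)$.
\end{enumerate}
In particular, the times $\Ot(m^{2.78}\eps^{-2})$ and $\Ot(m^{2.78})$
can be achieved.
\end{theorem}

\begin{remarks}
\begin{itemize}
\item Schoolbook multiplication has $\omega=3$ and $\omega'=5/2$, which
gives $\Ot(m^3\eps^{-2})$. Strassen's algorithm already gives an exponent
below $2.96$.
\item The aspect ratio $R$ enters only through its logarithm.
\item The Markov chains are simulated with numbers of $O(L)$ bits.
\item The bound takes no advantage of $n$ being smaller than~$m$. When
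$m$ is much larger than~$n^2$, the algorithm of~\cite{JLLV} is faster.
We have not tried to economise on powers of~$L$.
\end{itemize}
\end{remarks}

The rest of the paper is the proof.

\section{Cooling schedule}\label{sec:cool}
Add a coordinate $\lambda$, and write $z=(x,\lambda)$. Let
$s_1,\ldots,s_M$, where $M=m+2n$, be the affine functions
$$1-a_i\cdot x\quad(1\leq i\leq m),\qquad \lambda\pm x_j\quad(1\leq j\leq n).$$
We call $s_i$ the {\it slack\/} at {\it wall\/}~$i$. The $M\times(n+1)$
matrix $A$ of linear parts satisfies $2I\preceq A^\tp A\preceq2MI$. Put
$\delta=H^{-14}$. On the set where all slacks are positive, define
$$
f(z)=\exp\Big(-\theta\lambda-\sum_iU(s_i)\Big),\qquad
U(s)=-\alpha\ln s-4\ln\frac s{s+\delta},
$$
with parameters $\theta>0$ and $\alpha\geq0$. For $\alpha\leq1$ we have
\begin{equation}\label{eq:U}
\max\Big\{0,\frac4s-\frac4\delta\Big\}<-U'\leq\frac5s,\qquad
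(U')^2\leq5U''\leq\frac{25}{s^2}.
\end{equation}
To see that $(U')^2\leq5U''$, note that $e^{-U}$ is a product of five
positive concave functions~$g$, each satisfying $(-\ln g)''\geq(g'/g)^2$,
and apply Cauchy--Schwarz.

Let $D=n+1+5M$, $q=10L$ and $J=q\lceil\sqrt D\,\rceil$. The schedule
consists of {\it phases\/} $p=0,1,\ldots,N$, starting at $\alpha=1$,
$\theta=H^8$. Each phase $p\geq1$ has a {\it length\/} $\ell_p\geq1$.
\begin{itemize}
\item First divide $\theta$ by $1+1/J$ in each phase, until
$\theta\leq H^{-6}$. These phases have $\ell_p=1$.
\item Then set $\alpha=(j/J)^2$ for $j=J-1,\ldots,0$. These phases have
$\ell_p=J/(j+1)$.
\end{itemize}
Observe that
\begin{equation}\label{eq:length}
N\leq\sum_p\ell_p=\Ot(\sqrt m\,).
\end{equation}
Write $f_p$ for the function $f$ in phase~$p$, $Z_p$ for its integral,
$\pi_p$ for the distribution with density $f_p/Z_p$, and
$\mu_p\in\reals^M$ for the vector of mean slacks under~$\pi_p$.

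\begin{lemma}\label{lem:cool}
For $p\geq1$, and in (iv) also for $p=0$:
\begin{enumerate}
\item[(i)] the ratio $\rho_p=d\pi_{p-1}/d\pi_p$ satisfies
$\pi_{p-1}(\rho_p>2)\leq4H^{-10}$;
\item[(ii)] the covariance matrix of $(s_i/\mu_{p,i})_i$ under $\pi_p$
has norm at most $8\ell_p^2$;
\item[(iii)] $\|\ln\mu_p-\ln\mu_{p-1}\|_\infty\leq1$ and
$\|\ln\mu_p-\ln\mu_{p-1}\|_2\leq\ell_p$;
\item[(iv)] under $\pi_p$ we have $\theta\,\Ex\lambda\leq D$, and
$\Ex s_i^{-2}$, $\mu_{p,i}$ and $1/\mu_{p,i}$ are at most $H^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) From phase $p-1$ to phase $p$ one parameter decreases, say from
$a+\Delta$ to~$a$. Let $F=\ln\int f$, as a function of this parameter.
Then $F''$ is the variance of the {\it score}, which is $-\lambda$ or
$\sum_i\ln s_i$.

If the parameter is $\theta$, introduce one extra coordinate under the
graph of each concave factor. This exhibits $f$ as a marginal of
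$e^{-\theta\lambda}$ on a convex set in~$\reals^D$, so
Theorem~\ref{thm:facts}(a) gives $F''\leq\beta^2$ with
$\beta(\theta)=\sqrt D/\theta$.

For any $\alpha>0$ the Hessian of $-\ln f$ dominates
$\alpha A^\tp\diag(s)^{-2}A$. By Theorem~\ref{thm:facts}(b), a function
$\phi$ with gradient $A^\tp u(z)$ therefore satisfies
\begin{equation}\label{eq:BL}
\Var\phi\leq\alpha^{-1}\,\Ex\sum_iu_i^2s_i^2.
\end{equation}
If the parameter is $\alpha$, take $u_i=1/s_i$ to get $F''\leq\beta^2$
with $\beta(\alpha)=\sqrt{M/\alpha}$.

In both cases $\beta$ is decreasing and
$\int_a^{a+\Delta}\beta\leq\sqrt D/J\leq1/q$. So for any $a'\geq a$,
$$
F(a'+2\Delta)-2F(a'+\Delta)+F(a')
\leq\int_0^\Delta\!\!\int_0^\Delta\beta(a+t)\beta(a+t')\,dt\,dt'\leq q^{-2}.
$$
Now $\ln\Ex_{\pi_p}\rho_p^q=F(a+q\Delta)-F(a)-q(F(a+\Delta)-F(a))$ is a
sum of $\binom q2$ such second differences. Hence
$\Ex_{\pi_p}\rho_p^q\leq2$, and $\pi_{p-1}(\rho_p>2)\leq2^{2-q}$.

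(ii) Apply (\ref{eq:BL}) to linear functions and use
Theorem~\ref{thm:facts}(d). The norm in question is at most $2/\alpha$.
It is also at most the trace, which is at most~$M$. The smaller of the
two bounds is at most $8\ell_p^2$, and this holds throughout
$[a,a+\Delta]$.

(iii) The derivative of $\ln\Ex s_i$ in the parameter is the covariance
of $s_i/\Ex s_i$ with the score. Each such covariance is at most $\beta$
in absolute value, and by the proof of~(ii) the vector of them has norm
at most $\sqrt8\,\ell_p\beta$. Integrate over $[a,a+\Delta]$.

(iv) Let $W=-\ln f$. Since $f$ vanishes to fourth order at each wall,
the identity $\Ex[X\cdot\nabla W]=\Ex\operatorname{div}X$ holds for the
two vector fields below. With $X=z$, it gives
$$
\theta\,\Ex\lambda=n+1-\sum_i\Ex\big[U'(s_i)(s_i-s_i(0))\big]\leq D.
$$
Now take $X=(z^*-z)/s_i$, where $z^*=(0,1)$ has all slacks equal to~1.
By~(\ref{eq:U}),
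$$
X\cdot\nabla W\leq\frac{\theta+5M+4/\delta}{s_i}-\frac4{s_i^2},
\qquad\operatorname{div}X\geq-\frac{n+1}{s_i}-\frac1{s_i^2}.
$$
Thus $3\,\Ex s_i^{-2}\leq(\theta+D+4/\delta)\,\Ex s_i^{-1}$. By Jensen's
inequality this bounds $\Ex s_i^{-2}$, and then $1/\mu_{p,i}$. Finally,
$s_i\leq\max\{1+R,2\lambda\}$ bounds $\mu_{p,i}$.
\end{proof}

The schedule begins at an explicit distribution and ends at the one we want.

\begin{lemma}\label{lem:ends}
Up to factors $1+O(H^{-5})$,
$$
Z_0=(4/3)^n(3n)!\,H^{-8(3n+1)}\quad\text{and}\quad Z_N=\vol K/\theta_N,
$$
where $\theta_N$ is the final value of~$\theta$. Up to $O(H^{-5})$ in
total variation, $x$ is uniform on $K$ under~$\pi_N$, and $\pi_0$ is the
result of the following trial. Let $\lambda$ be a sum of $3n+1$
independent exponentials of rate~$H^8$, and independently let each
$x_j/\lambda$ be the median of three uniform points of $[-1,1]$.
\end{lemma}

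\begin{proof}
In each case we write $f$ as a reference function times a factor~$G$,
and show that $\Ex|G-1|=O(H^{-5})$ under the normalised reference.

For $p=0$ the reference is $e^{-\theta\lambda}\prod_j(\lambda^2-x_j^2)$
on $\|x\|_\infty<\lambda$. It has the stated integral and corresponds to
the stated trial. Since $|a_i\cdot x|\leq\sqrt n\lambda$,
$$
1-m\sqrt n\lambda-8m\delta-4\delta\sum_{j,\pm}\frac1{\lambda\pm x_j}
\leq G\leq e^{m\sqrt n\lambda}.
$$
(The lower bound is trivial if $\sqrt n\lambda>1/2$.) The sum has
expectation~$H^8$, and $\Ex e^{m\sqrt n\lambda}=1+O(H^{-5})$.

For $p=N$ the reference is $e^{-\theta\lambda}$ on $K\times(0,\infty)$,
and $0\leq G\leq1$. Except with probability
$\theta(R+1)+nH^{-6}=O(H^{-5})$, we have $\lambda\geq R+1$ and
$x\in(1-H^{-6})K$. Then all slacks are at least $H^{-6}$, so
$G\geq1-4MH^{-8}$.
\end{proof}

\section{The ideal chain}\label{sec:ideal}
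In this section and the next, fix a phase $p\geq1$ and drop it from the
notation. Fix also a vector of {\it scales\/} $\sigma$ that is
{\it admissible}, meaning $\|\ln\sigma-\ln\mu\|_\infty\leq3$.

We use the scaled slacks $y_i=s_i/\sigma_i$ as coordinates. They range
over a convex set~$\states$, open in a translate of an
$(n+1)$-dimensional subspace $E\subseteq\reals^M$. Let $\Pi$ be the
orthogonal projection onto~$E$. The density of $\pi$ on $\states$ is
proportional to~$e^{-W}$, where
$$
W(y)=c\cdot y+\sum_iU_i(y_i),\qquad U_i(t)=U(\sigma_it),\qquad
c\cdot y=\theta\lambda.
$$
As $\lambda$ is the average of two slacks, we may take $|c|\leq H^{O(1)}$.
By~(\ref{eq:U}), $0<-U_i'\leq5/y_i$ and
$(U_i')^2\leq5U_i''\leq25/y_i^2$. Theorem~\ref{thm:facts}(d) and
Lemma~\ref{lem:cool}(iv) give
\begin{equation}\label{eq:small}
\pi(y_i\leq t)\leq\min\{e^3t,\,H^{O(1)}t^2\},\quad\text{and hence}\quad
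\Ex_\pi[1/y_i]=O(L).
\end{equation}

Give the state a velocity $v\in E$. Between kicks the motion is
$\dot y=v$, $\dot v=-\Pi c$. Each wall $i$ has an independent Poisson
process of {\it atoms\/} $(t,u,g)$, whose intensity is Lebesgue measure
in $t,u>0$ times standard Gaussian measure in~$g$. At the time $t$ of
an atom, perform the following trial.
\begin{enumerate}
\item Set $w:=v_i+\sqrt{2-\Pi_{ii}}\;g$.
\item If $u<U_i'(y_i)\,w$, then {\it kick\/}: set $v:=v-w\,\Pi e_i$.
\end{enumerate}
A kick has $w<0$, so it pushes away from the wall.

One step of the {\it ideal chain\/} $P$ from $y$ is as follows. Draw
$v\sim N(0,\Pi)$, run the process for an independent exponential time
$\tau$ of mean~$\ell$, and discard the velocity.

\begin{theorem}\label{thm:gap}
The process is well defined from almost every start, and preserves
$\nu=\pi\otimes N(0,\Pi)$. The kernel $P$ is reversible with respect
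to~$\pi$, is positive semidefinite, and has spectral gap $\Omega(1/L)$.
\end{theorem}

\begin{proof}
Let $\xi,\xi'$ be independent standard Gaussians in~$\reals^M$. If
$v\sim N(0,\Pi)$, the pair $(v,w)$ for wall~$i$ has the law of
$(\Pi\xi,\xi_i+\xi_i')$. In these terms a kick is the reflection
$(\xi_i,\xi_i')\mapsto(-\xi_i',-\xi_i)$.

{\it Invariance.} For the moment, kill the process if it reaches the
boundary or if kicks accumulate. Let $S$ be the operator that reverses
the velocity. Its transition operator $Q_t$ is a sum, over the number of
kicks and integrated over their times, of alternating products of two
operators: flight without a kick, and a kick weighted by its rate. We
claim that each of these operators~$X$ has adjoint $SXS$ with respect
to~$\nu$.

Flight preserves Lebesgue measure and $c\cdot y+|v|^2/2$. The total kick
rate $\Lambda$ satisfies
$\Lambda(y,v)-\Lambda(y,-v)=\sum_iU_i'(y_i)v_i$. So the density of $\nu$
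at the start of a flight, times the probability of completing it without
a kick, is the same for the flight and its reversal. For a kick, compose
the reflection with $(\xi,\xi')\mapsto-(\xi,\xi')$. This preserves the
Gaussian measure and~$w$, hence the rate, and it turns the transition
$v\to v'$ into $-v'\to-v$. The claim follows.

Therefore $Q_t^*=SQ_tS$, and in particular $\nu Q_t\leq\nu$.
By~(\ref{eq:small}), both the number of kicks and $\int\sum_i dt/y_i$ have
finite expectation on bounded time intervals. So kicks do not
accumulate, and the boundary is not reached, since that would make the
integral diverge. Thus there is no killing, $\nu$ is invariant, and $P$
is reversible. In the stationary process, for $\psi\in L^2(\pi)$,
$$
\langle\psi,P\psi\rangle
=\Ex\Big(\int_0^\infty\ell^{-1}e^{-t/\ell}\psi(y(t))\,dt\Big)^2\geq0.
$$

{\it A test function.} Take all derivatives within $E$, and write
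$\partial_i\phi$ for the $i$th coordinate of $\nabla\phi\in E$. Let
$\calA\phi=\Delta\phi-\nabla W\cdot\nabla\phi$. For
$\phi\in C_c^\infty(\states)$, integration by parts gives Bochner's identity
\begin{equation}\label{eq:Bochner}
\|\calA\phi\|^2=\Ex_\pi\Big[\|\nabla^2\phi\|_F^2
+\sum_iU_i''\,(\partial_i\phi)^2\Big],
\end{equation}
where unmarked norms are in $L^2$. Put $h(y,v)=v\cdot\nabla\phi(y)$, and
let $\calG$ be the generator of the process. With $w_i=\xi_i+\xi_i'$, the
function $\calG h$ is the conditional expectation, given $y$ and
$v=\Pi\xi$, of
$$
\xi\cdot\nabla^2\phi\,\xi-c\cdot\nabla\phi
-\sum_iU_i'\,\partial_i\phi\;w_i^2\mathbf1_{w_i<0}.
$$
The variables $w_i^2\mathbf1_{w_i<0}$ are independent, with mean~1 and
variance~5. So for fixed~$y$ the displayed quantity has mean $\calA\phi$
and variance at most
$4\|\nabla^2\phi\|_F^2+10\sum_i(U_i'\,\partial_i\phi)^2$. Since
$(U_i')^2\leq5U_i''$, identity~(\ref{eq:Bochner}) yields
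\begin{equation}\label{eq:Gh}
\Ex_\nu[\calG h\mid y]=\calA\phi,\qquad\|\calG h\|\leq8\|\calA\phi\|.
\end{equation}
Also $\|h\|^2=\|\nabla\phi\|^2\leq(\Var\phi)^{1/2}\|\calA\phi\|$. By
Theorem~\ref{thm:facts}(c) and Lemma~\ref{lem:cool}(ii), it follows that
\begin{equation}\label{eq:h}
\|h\|=O(\ell\sqrt L\,)\,\|\calA\phi\|.
\end{equation}

{\it The gap.} Let $\psi$ have mean~0 and norm~1 under~$\pi$, and put
$\gamma=1-\langle\psi,P\psi\rangle$. Run the stationary process, and let
subscripts denote evaluation at a time. As $\tau$ is exponential,
Dynkin's formula reads
$$
\Ex[\psi_0(h_\tau-h_0)]=\ell\,\Ex[\psi_0\,(\calG h)_\tau].
$$
Here $\Ex[\psi_0h_0]=\Ex[\psi_\tau h_\tau]=0$ and
$\Ex[\psi_\tau(\calG h)_\tau]=\langle\psi,\calA\phi\rangle$. So
$$
\langle\psi,\calA\phi\rangle
=\Ex\big[(\psi_0-\psi_\tau)\,(h_\tau/\ell-(\calG h)_\tau)\big]
\leq\sqrt{2\gamma}\;O(\sqrt L\,)\,\|\calA\phi\|,
$$
by (\ref{eq:Gh}), (\ref{eq:h}) and $\Ex(\psi_0-\psi_\tau)^2=2\gamma$.
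Letting $\calA\phi$ tend to $\psi$ gives $\gamma=\Omega(1/L)$.

It remains to justify this last step. We may assume that $\psi$ is smooth
and bounded. Take the Friedrichs extension of~$\calA$. Its resolvent is
sub-Markovian, and its kernel contains only constants. For $\kappa>0$ the
function $\phi=(\calA-\kappa)^{-1}\psi$ is bounded, and smooth by
elliptic regularity. Moreover $\calA\phi$ is bounded, and tends to $\psi$
in $L^2$ as $\kappa\to0$. So it suffices to cut off a fixed such~$\phi$.

Choose $\chi\in C_c^\infty(\states)$ that vanishes where $\min_iy_i\leq t$,
equals~1 where $\min_iy_i\geq2t$ and $|y|\leq1/t$, and has derivatives of
order~$r$ bounded by $O(t^{-r})$. (In this paragraph, constants may depend
on everything except~$t$.) The density vanishes to fourth order at the
walls and has exponential tails, so $\pi(\chi\neq1)=O(t^5)$. On the
support of $\chi$ we have $|\nabla W|=O(1/t)$. Hence
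$\|\phi\calA\chi\|^2=O(t)$, and
$$
\Ex_\pi\big[|\nabla\chi|^2|\nabla\phi|^2\big]
=\Ex_\pi\big[\tfrac12\phi^2\calA(|\nabla\chi|^2)
-|\nabla\chi|^2\phi\,\calA\phi\big]=O(t).
$$
Thus $\calA(\chi\phi)=\chi\calA\phi+2\nabla\chi\cdot\nabla\phi
+\phi\calA\chi$ tends to $\calA\phi$ as $t\to0$.
\end{proof}

\section{The implemented chain}\label{sec:impl}
Call a distribution {\it warm\/} if it is within $O(H^{-5})$, in total
variation, of one whose density with respect to $\pi$ is at most~3. We
simulate one step of $P$ for $k\leq\lceil\sqrt m\,\rceil$ chains at once.
For each chain the computer holds an approximation $\yhat$ to the ideal
state~$y$.

\begin{theorem}\label{thm:sim}
There is a constant $C_0$ such that the following holds for every constant
$C_1\geq C_0$. Given $\Pi$ to $O(L)$ bits, one can simulate a step of $k$
chains with warm starts, using $O(L)$-bit numbers, and couple the
simulation with the ideal step so that:
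\begin{enumerate}
\item each chain has an exceptional event of probability $O(H^{-5})$,
outside which an initial error $|\yhat-y|\leq H^{-C_0}$ implies that the
vector $\yhat-y$ changes by at most $H^{-C_1}$;
\item the result for each chain depends only on its own start and its
own randomness;
\item the expected time, counted only when all initial errors are this
small and no exceptional event occurs, is $\Ot(\ell\,m^{5/4+\omega'/2})$.
\end{enumerate}
\end{theorem}

The proof occupies three subsections. All probabilities and expectations
for the ideal process may be computed in stationarity, at the cost of a
factor~3 and an exceptional event.

\subsection{Typical trajectories}
There are $y_*=H^{-O(1)}$, $V=O(L)$ and $B=\Ot(m\ell)$ such that, except
with probability $O(H^{-5})$, we have $\tau\leq V\ell$ and, throughout
$[0,V\ell]$:
\begin{enumerate}
\item[(T1)] $y_*\leq y_i\leq V$ and $|v_i|\leq V$ for all $i$, and
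$|w|\leq V$ at every kick;
\item[(T2)] there are at most $B$ kicks;
\item[(T3)] no atom has $|u-U_i'(y_i)w|\leq H^{-8}$, and every atom with
$u\leq20V/y_*$ has $|g|\leq V$.
\end{enumerate}

For (T1), note that $v$ is affine in time between kicks. So it is enough
to bound it at the two ends of the interval and at kicks. By
stationarity, (\ref{eq:small}) and Gaussian tails, the expected number of
kicks just before which $\max\{|w|,\|v\|_\infty\}>V/2$ is at most
$H^{O(1)}e^{-\Omega(V^2)}$. Any other kick leaves $\|v\|_\infty\leq V$.
Given this bound on speed, it suffices that $2y_*\leq y_i\leq V/2$ on a
time grid of spacing $y_*/V$. By (\ref{eq:small}) and
Theorem~\ref{thm:facts}(d), this fails with probability at most
$$
O(MV^2\ell/y_*)\,\big(H^{O(1)}y_*^2+e^{-\Omega(V)}\big).
$$
Choose $y_*$ first and then~$V$. For (T3), the expected numbers of
offending atoms are at most $2MV\ell H^{-8}$ and $H^{O(1)}e^{-V^2/2}$.

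For (T2) a bound in expectation is not enough, so we argue as follows,
stopping the process if (T1) fails. Let $\bar y=\Ex_\pi y$, so that
$e^{-3}\leq\bar y_i\leq e^3$, and put $\Phi=v\cdot(\bar y-y)$. Then
$|\Phi|\leq MV^2$. Between kicks, by Lemma~\ref{lem:cool}(iv),
$$
\dot\Phi=-|v|^2-\theta(\Ex_\pi\lambda-\lambda)\geq-MV^2-D.
$$
Since $\bar y-y\in E$, a kick at wall $i$ adds $|w|(\bar y_i-y_i)$
to~$\Phi$. Summing over kicks,
$$
e^{-3}\sum|w|\leq\Ot(m\ell)+\sum|w|\,y_i.
$$
The last sum has increments at most $V^2$. Its compensator grows at rate
at most $\sum_iy_i|U_i'|V^2\leq5MV^2$. So by Bernstein's inequality for
martingales it is $\Ot(m\ell)$, except with probability $H^{-5}$, and then
$\sum|w|=\Ot(m\ell)$.

Given the past, and given that a kick occurs at wall~$i$, the size
$r=|w|$ has density proportional to
$r\exp\big(-(r+v_i)^2/(4-2\Pi_{ii})\big)$. The exponential varies by a
bounded factor on $[0,2/V]$. So each kick has $|w|\geq1/V$ with
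conditional probability $\Omega(1)$, and (T2) follows by the Chernoff bound.

\subsection{Inspections and rounding errors}
The computer does not follow every coordinate. It {\it inspects\/} each
wall at time~0 and at certain later times, kept in a priority queue. An
inspection of wall $i$ computes approximations $\yhat_i$ and $\hat v_i$ to
the current $y_i$ and~$v_i$. The next inspection of that wall is set for
the earlier of
\begin{itemize}
\item a {\it deadline}, $\yhat_i/(3V)$ time units later;
\item the next atom of wall $i$ with $u<10V/\yhat_i$.
\end{itemize}
In the second case, the inspection also performs the trial for that
atom, using computed values.

Suppose that (T1) holds and that the reading $\yhat_i$ is accurate to
$y_*/10$. Until the deadline, $y_i$ stays in $[\yhat_i/2,2\yhat_i]$. A
kick needs $u<5V/y_i$, so no kick is missed. Every inspected atom has
$u\leq20V/y_i$, and every wait that ends in a deadline contributes
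$\Omega(1/V)$ to $\int dt/y_i$. Hence the number $I$ of inspections is
bounded by a function of the ideal process with expectation
\begin{equation}\label{eq:insp}
M+O(V)\;\Ex\int_0^\tau\sum_i\frac{dt}{y_i}=\Ot(m\ell).
\end{equation}

Now for precision. Round all data to $b$ binary places, where $b$ is a
large multiple of~$L$. In particular, time is divided into ticks of
length~$2^{-b}$. Except with probability $H^{O(1)}2^{-b}$, no two atoms
with $u\leq20V/y_*$ share a tick, and none shares a tick with~$\tau$. The
rounded exponential, uniform and Gaussian variables that we need can each
be generated in time $\Ot(1)$, with total variation error~$2^{-b}$. So
outside an exceptional event they are the roundings of the ideal ones.

Let the initial velocity be $\Pi\xi$. Suppose the computer has so far
made the same decisions as the ideal process, recording kicks of sizes
$\hat w_j$ at walls $i_j$ and times~$t_j$. Define
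\begin{equation}\label{eq:rep}
\begin{split}
\tilde v(t)&=\Pi\Big(\xi-tc-\sum_{t_j\leq t}\hat w_je_{i_j}\Big),\\
\tilde y(t)&=\yhat(0)+\Pi\Big(t\xi-\tfrac12t^2c
-\sum_{t_j\leq t}(t-t_j)\hat w_je_{i_j}\Big).
\end{split}
\end{equation}
The readings, and the final position, are obtained by evaluating
(\ref{eq:rep}) exactly on the rounded data and then rounding the answer.
They differ from (\ref{eq:rep}) by at most $\eta=H^{O(1)}2^{-b}$.

The error $\tilde v-v$ lies in $E$, starts at~0, and is constant between
kicks. At a kick on wall~$i$ it is multiplied by
$$\mathrm{Id}-(\Pi e_i)(\Pi e_i)^\tp,$$
and a term $O(\eta)$ is added. This matrix has norm at most~1, because
$|\Pi e_i|\leq1$. So errors are never amplified: $|\tilde v-v|=O(B\eta)$,
and $\tilde y-y$ moves by $O(BV\ell\eta)$.

Choose $b$ so that these errors are well below $H^{-C_1}$. The readings
are then accurate to $2H^{-C_0}$. Since $U_i''\leq5/y_i^2$, a large
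enough $C_0$ ensures that the computed value of $u-U_i'(y_i)w$ is accurate
to~$H^{-9}$. By (T3) the next decision also agrees with the ideal one.
Part~1 of Theorem~\ref{thm:sim} follows by induction.

\subsection{Running time}
For each chain, store $\Pi\xi$ and $\Pi c$, together with the two vectors
$\Pi\sum\hat w_je_{i_j}$ and $\Pi\sum t_j\hat w_je_{i_j}$, summed over its
older kicks. The more recent kicks are kept in a {\it buffer}. An
inspection reads one coordinate of the stored vectors and adds one term
for each kick in the buffer. Call this a unit of {\it work\/} per buffered
kick. A {\it flush\/} transfers the buffers of all the chains into the
stored vectors. It takes two matrix products, and so time $\Ot(T)$, where
$T=m^{\omega'}$. The arithmetic is exact, so the readings do not depend on
when flushes occur. This proves part~2.

We proceed in rounds. If $k'$ chains are unfinished, run each until it
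finishes or has done $T/k'$ units of work, and then flush. Apart from
$\Ot(1)$ per inspection, a round takes time $\Ot(T)$.

Suppose that exactly $r$ rounds have $\kappa/2<k'\leq\kappa$. More than
$\kappa/2$ chains enter the last of them, and each of these has used its
full allowance in the previous $r-1$. In each such round, the number of
its inspections times the number of its kicks is at least $T/\kappa$. By
Cauchy--Schwarz, such a chain satisfies
$$(r-1)\sqrt{T/\kappa}\leq\sqrt{IB}.$$
Squaring and summing over chains gives $(r-1)^2T/2\leq B\sum I$. There are
$O(L)$ dyadic values of~$\kappa$, so the total time is
$$
\Ot\Big(T+\sqrt{TB\textstyle\sum I}+\textstyle\sum I\Big).
$$
By (T2), (\ref{eq:insp}) and Jensen's inequality, its expectation is
$\Ot(\ell\,m^{5/4}\sqrt T\,)$. This completes the proof of
Theorem~\ref{thm:sim}.\qed

\section{Application: the volume of a polytope}\label{sec:app}
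We now prove Theorem~\ref{thm:main}. Start a population of independent
chains from the trial in Lemma~\ref{lem:ends}. In phase $p=1,\ldots,N$,
apply $O(L^2)$ steps of the chain for~$\pi_p$ to each, in batches of at
most $\lceil\sqrt m\,\rceil$.

Consider first one ideal chain, run with any fixed admissible scales. By
Theorem~\ref{thm:gap}, phase $p$ takes any distribution of density at
most~5 with respect to $\pi_p$ to within $H^{-7}$ of~$\pi_p$. By
Lemma~\ref{lem:cool}(i) and induction, the chain ends phase $p$ within
$O(H^{-5}+pH^{-7})=O(H^{-5})$ of~$\pi_p$, and every step has a warm start.

Now compare it with its implementation. The scales and their reciprocals
are at most $H^{O(1)}$. So by Theorem~\ref{thm:sim}, each step adds at most
$H^{O(1)-C_1}$ to the error in the unscaled slacks. There are fewer than
$H$ steps. For large $C_1$, and outside exceptional events, the error
therefore stays below any prescribed power of~$1/H$.

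\paragraph{Finding the scales.}
For each $p<N$ the population includes a {\it pilot group\/} of $O(L^3)$
chains, which is retired at the end of phase~$p$. Let $\muhat_p$ be the
average of its computed slack vectors. The scales $\sigma_p$ used in phase
$p+1$ will depend only on $\muhat_0,\ldots,\muhat_p$. So if we condition on
the groups already retired, the other chains are independent and have been
run with fixed scales, and the previous two paragraphs apply to them. In
particular, if the earlier scales were admissible, then
Theorem~\ref{thm:facts}(d) and Bernstein's inequality give
\begin{equation}\label{eq:est}
\|\ln\muhat_p-\ln\mu_p\|_\infty\leq1/(4L),
\end{equation}
outside the chains' exceptional events and one more of probability~$H^{-5}$.

Put $\sigma_0=\muhat_0$. For $p\geq1$, let $p'$ be $p$ with its lowest
binary~1 removed, and let
$$
S_p=\big\{i:|\ln\muhat_{p,i}-\ln\muhat_{p',i}|>1/L\big\}.
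$$
Let $\sigma_p$ agree with $\muhat_p$ on $S_p$ and with $\sigma_{p'}$
elsewhere. As $p$ has at most $L$ binary digits,
$\|\ln\sigma_p-\ln\muhat_p\|_\infty\leq1$. By (\ref{eq:est}) and
Lemma~\ref{lem:cool}(iii), $\sigma_p$ is admissible for phase $p+1$.

\paragraph{Maintaining the projection.}
On $S_p$ the vectors $\ln\mu_p$ and $\ln\mu_{p'}$ differ by at least
$1/(2L)$. So Lemma~\ref{lem:cool}(iii) gives
$\sqrt{|S_p|}\leq2L\sum_{p'<r\leq p}\ell_r$. Each $r$ lies in at most $L$
of the intervals $(p',p]$, and hence by~(\ref{eq:length})
\begin{equation}\label{eq:ranks}
\sum_p\sqrt{|S_p|}=\Ot(\sqrt m\,).
\end{equation}

With $\Sigma_p=\diag(\sigma_p)$, the projection we need is
$\Sigma_p^{-1}G_p\Sigma_p^{-1}$, where
$G_p=A(A^\tp\Sigma_p^{-2}A)^{-1}A^\tp$. Compute $G_0$ directly. For
$p\geq1$, put $G=G_{p'}$ and $S=S_p$, and let $\Delta$ be the $S\times S$
block of $\Sigma_p^{-2}-\Sigma_{p'}^{-2}$. Woodbury's identity gives
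$$
G_p=G-G_{\cdot S}\,(\mathrm{Id}+\Delta G_{SS})^{-1}\Delta\,G_{S\cdot}.
$$
The inverse here equals $\mathrm{Id}-\Delta(G_p)_{SS}$. So all the matrices
involved have norm $H^{O(1)}$, and Newton's iteration finds each inverse
with $O(L)$ products. An update magnifies errors by at most $H^{O(1)}$, and
$G_p$ is at most $L$ updates away from~$G_0$. Thus $\Ot(1)$ bits of working
precision suffice.

An update of rank $r\geq1$ takes time $\Ot(m^2r^{\omega-2})$, and
$r^{\omega-2}\leq\sqrt r\,(1+M^{\omega-5/2})$. By~(\ref{eq:ranks}), all the
projections together take time $\Ot(m^{5/2}+m^\omega)$.

\paragraph{The output.}
Besides the pilot groups, the population has $k_*$ chains that run to the
end. We condition on the pilot groups, and assume that the scales are
admissible.

For sampling, take $k_*=\lceil\sqrt m\,\rceil$, and recover each $x_j$ from
the slacks $\lambda\pm x_j$. By Lemma~\ref{lem:ends}, the ideal outputs are
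jointly within $O(H^{-4})$ of independent uniform points of~$K$.

For the volume, take $k_*=\lceil CN/\eps^2\rceil$, with $C$ a large
constant. At the end of phase~$p$, let $Y_p$ be the average of
$f_{p-1}/f_p$ over these chains. Output $\theta_NZ_0/\prod_pY_p$, using the
value for $Z_0$ in Lemma~\ref{lem:ends}. Each ratio $f_{p-1}/f_p$ can be
computed from the slacks, in floating point, in time $\Ot(m)$. By (T1) its
relative error can be made at most~$H^{-5}$, so we may analyse the ideal
chains instead.

Write $Y_p=(1+X_p)Z_{p-1}/Z_p$. Outside exceptional events, $X_p$ is the
average of $k_*$ independent copies of $r_p=\min\{\rho_p,2\}-1$, evaluated
at the end of phase~$p$. We have $|r_p|\leq1$, and $\Ex r_p=O(H^{-5})$ by
Lemma~\ref{lem:cool}(i).

Different phases are almost uncorrelated. Indeed, weight the distribution
at the end of phase $p$ by $1+r_p$. By Lemma~\ref{lem:cool}(i), the result
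is within $O(H^{-5})$ of a distribution of density at most~5 with respect
to~$\pi_{p+1}$. It therefore ends each later phase $t$ within $O(H^{-5})$
of~$\pi_t$, and so $\Ex[r_pr_t]=O(H^{-5})$. Consequently both
$\Ex(\sum_pX_p)^2$ and $\Ex\sum_pX_p^2$ are at most
$N/k_*+O(N^2H^{-5})$.

So with probability at least $0.9$ we have $|\sum_pX_p|\leq\eps/4$ and
$\sum_pX_p^2\leq\eps^2/16$. Then $|\sum_p\ln(1+X_p)|\leq\eps/3$, and by
Lemma~\ref{lem:ends} the output is within a factor $1\pm\eps$ of $\vol K$.

\paragraph{Total cost.}
The pilot groups fill $\Ot(1)$ batches. The other chains fill one batch
for sampling, and $\Ot(\eps^{-2})$ batches for the volume. By
Theorem~\ref{thm:sim} and~(\ref{eq:length}), taking one batch through the
schedule has expected cost
$$
\Ot\Big(\sum_p\ell_p\,m^{5/4+\omega'/2}\Big)=\Ot(m^{7/4+\omega'/2}),
$$
counted when nothing exceptional happens. Adding the cost of the
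projections gives the bound in Theorem~\ref{thm:main}. Call that
bound~$T_*$.

The whole population makes $\Ot(m\eps^{-2})\leq H^3$ steps, so all the
exceptional events together have probability $O(H^{-2})$. Abort the
computation if its time reaches $10T_*/\eps$. By Markov's inequality this
adds at most $\eps/10$ to the probability of failure. The exceptional
events then contribute only $O(H^{-2}T_*/\eps)=O(T_*)$ to the expected
time. This completes the proof of Theorem~\ref{thm:main}.\qed

\begin{remark}
Even if $\omega'=2$, our method gives the exponent $11/4$. The
parallelepiped suggests $\omega$ as the natural limit. We do not know
whether the volume of every polytope with $m$ facets can be approximated
in that time.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BP65} R. E. Barlow and F. Proschan, {\it Mathematical Theory of
Reliability}, Wiley, 1965.

\bibitem{BFR19} J. Bierkens, P. Fearnhead and G. Roberts, The zig-zag
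process and super-efficient sampling for Bayesian analysis of big data,
{\it Ann. Statist.} 47 (2019).

\bibitem{BL76} H. J. Brascamp and E. H. Lieb, On extensions of the
Brunn--Minkowski and Pr\'ekopa--Leindler theorems, {\it J. Funct. Anal.}
22 (1976).

\bibitem{CLW23} Y. Cao, J. Lu and L. Wang, On explicit $L^2$-convergence
rate estimate for underdamped Langevin dynamics, {\it Arch. Ration. Mech.
Anal.} 247 (2023).

\bibitem{CLS19} M. B. Cohen, Y. T. Lee and Z. Song, Solving linear
programs in the current matrix multiplication time, {\it STOC}, 2019.

\bibitem{CW90} D. Coppersmith and S. Winograd, Matrix multiplication via
arithmetic progressions, {\it J. Symbolic Comput.} 9 (1990).

\bibitem{CV18} B. Cousins and S. Vempala, Gaussian cooling and $O^*(n^3)$
algorithms for volume and Gaussian volume, {\it SIAM J. Comput.} 47 (2018).

\bibitem{DMS15} J. Dolbeault, C. Mouhot and C. Schmeiser, Hypocoercivity
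for linear kinetic equations conserving mass, {\it Trans. Amer. Math.
Soc.} 367 (2015).

\bibitem{DFK91} M. Dyer, A. Frieze and R. Kannan, A random polynomial-time
algorithm for approximating the volume of convex bodies, {\it J. ACM\/} 38
(1991).

\bibitem{EL24} A. Eberle and F. L\"orler, Space-time divergence lemmas and
optimal non-reversible lifts of diffusions on Riemannian manifolds with
boundary, arXiv:2412.16710.

\bibitem{FMW16} M. Fradelizi, M. Madiman and L. Wang, Optimal
concentration of information content for log-concave densities, {\it High
Dimensional Probability VII}, Birkh\"auser, 2016.

\bibitem{GP14} E. Gryazina and B. Polyak, Random sampling: billiard walk
algorithm, {\it European J. Oper. Res.} 238 (2014).

\bibitem{Jer03} M. Jerrum, On the approximation of one Markov chain by
another, arXiv:math/0312340.

\bibitem{JLLV} H. Jia, A. Laddha, Y. T. Lee and S. Vempala, Reducing
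isotropy and volume to KLS: faster rounding and volume algorithms,
arXiv:2008.02146.

\bibitem{Kla23} B. Klartag, Logarithmic bounds for isoperimetry and slices
of convex sets, {\it Ars Inveniendi Analytica\/} (2023).

\bibitem{LG12} F. Le Gall, Faster algorithms for rectangular matrix
multiplication, {\it FOCS}, 2012.

\bibitem{LV18} Y. T. Lee and S. Vempala, Convergence rate of Riemannian
Hamiltonian Monte Carlo and faster polytope volume computation,
{\it STOC}, 2018.

\bibitem{LV21} Y. T. Lee and S. Vempala, Tutorial on the robust interior
point method, arXiv:2108.04734.

\bibitem{LPST26} Y. P. Liu, R. Peng, A. Stepin and C. Tang, Near-optimal
oracle bounds for isotropic rounding, arXiv:2610.06706.

\bibitem{LS93} L. Lov\'asz and M. Simonovits, Random walks in a convex
body and an improved volume algorithm, {\it Random Structures
Algorithms\/} 4 (1993).

\bibitem{LV06} L. Lov\'asz and S. Vempala, Simulated annealing in convex
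bodies and an $O^*(n^4)$ volume algorithm, {\it J. Comput. System Sci.} 72
(2006).

\bibitem{LW22} J. Lu and L. Wang, On explicit $L^2$-convergence rate
estimate for piecewise deterministic Markov processes in MCMC algorithms,
{\it Ann. Appl. Probab.} 32 (2022).

\bibitem{MV19} O. Mangoubi and N. K. Vishnoi, Faster polytope rounding,
sampling, and volume computation via a sub-linear ball walk, {\it FOCS},
2019.

\bibitem{Mat91} J. Matou\v sek, Computing dominances in $E^n$,
{\it Inform. Process. Lett.} 38 (1991).

\bibitem{Vai89} P. M. Vaidya, Speeding-up linear programming using fast
matrix multiplication, {\it FOCS}, 1989.

\end{thebibliography}

\end{document}
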